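\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\Ent}{\mathsf{Ent}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}

\title{Almost Optimal Explicit $\Lambda(p)$ Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A set of integers is a $\Lambda(p)$ set if the $L_p$ and $L_2$ norms are comparable on trigonometric polynomials with frequencies in the set. For $p>2$, such a set has $O(N^{2/p})$ elements below $N$. Rudin matched this bound with explicit sets when $p$ is an even integer. Bourgain matched it for every $p$ with random sets, and derandomizing his theorem has remained open. For every real $p>2$ and every $\eps>0$, we give a deterministic polynomial time construction of subsets of $\{0,\dots,N-1\}$ that have size $N^{2/p-\eps}$ and $\Lambda(p)$ constant independent of $N$. The best exponent previously available was $1/\lceil p/2\rceil$. For all $2<p<q$, this yields an explicit $\Lambda(p)$ set that is not a $\Lambda(q)$ set. The same construction works for the Walsh system and gives explicit embeddings of $\ell_2^n$ into $\ell_p$ of dimension $O(n^{p/2+\eps})$ with constant distortion.

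Our analysis loosely resembles the method of iterated pseudorandom projections that Kothari and Meka used for spherical caps. The main new ingredient is a local-to-global principle for reverse H\"older inequalities on expander graphs.
\end{abstract}

\section{Introduction}

For a set $S$ of integers and a real $p\ge2$, let $K_p(S)$ be the least $K$ such that
\begin{equation}\label{eq:lambda}
\Big\|\sum_{s\in S}a_s e^{2\pi i s\theta}\Big\|_{L_p[0,1]}\le K\Big(\sum_{s\in S}|a_s|^2\Big)^{1/2}
\end{equation}
for all finitely supported complex coefficients. If $K_p(S)$ is finite, $S$ is called a \emph{$\Lambda(p)$ set}. These sets were introduced by Rudin \cite{Rud60} and are basic objects in harmonic analysis and the geometry of Banach spaces. They also have a natural meaning in derandomization. Inequality \eqref{eq:lambda} says that the phases $e^{2\pi i s\theta}$, all generated from the single seed $\theta$, obey Khintchine's inequality at the exponent $p$ just as independent phases would.

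A set $S\subseteq\{0,\dots,N-1\}$ always has $|S|=O(K_p(S)^2N^{2/p})$ (Fact~\ref{fact:basic}). We are interested in approaching this bound with sets that can be constructed efficiently.

\begin{definition}[Explicit $\Lambda(p)$ family]
A family $S_N\subseteq\{0,\dots,N-1\}$, $N\ge1$, is an \emph{explicit $\Lambda(p)$ family with exponent $\alpha$} if $\sup_NK_p(S_N)<\infty$, $|S_N|=\Omega(N^\alpha)$, and a deterministic algorithm lists $S_N$ in time $\poly(N)$.
\end{definition}

When $p=2h$ is an even integer, one can expand the $p$th power in \eqref{eq:lambda}, and it suffices that every integer have boundedly many representations as a sum of $h$ elements of $S$. This gives explicit families with the optimal exponent $2/p$ \cite{Rud60,BC62}. For other $p$ there is no such expansion. The existence of $\Lambda(p)$ sets of size $N^{2/p}$, known as the $\Lambda(p)$ set problem, was proved by Bourgain \cite{Bou89}, and Talagrand \cite{Tal95} later gave a second proof. Both proofs choose the set at random, and neither gives an efficient way to check the outcome.

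To our knowledge, the best exponent of an explicit family has remained $1/\lceil p/2\rceil$, which one gets by rounding $p$ up to an even integer. In particular, no explicit family with exponent above $1/2$ was known for any $p>2$. Rudin's conjecture that the squares form a $\Lambda(p)$ set for $p<4$ is still open, and the squares have exponent only $1/2$. We show that every exponent below the optimal one can be attained explicitly.

\begin{theorem}[Main Theorem]\label{thm:main}
For every real $p>2$ and every $\eps>0$, there is an explicit $\Lambda(p)$ family with exponent $2/p-\eps$.
\end{theorem}

For example, this gives an explicit $\Lambda(3)$ set with $\Omega(N^{0.66})$ elements below $N$ for every $N$. Such a set cannot be $\Lambda(4)$. The theorem also holds for characters of $\F_2^d$. There it gives a linear generator of $n$ signs that satisfies Khintchine's inequality at the exponent $p$ with seed length $(p/2+\eps)\log_2n+O(1)$, and the constant $p/2$ is optimal.

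Our result has two limitations. The $\Lambda(p)$ constant depends on $\eps$, so we do not reach the endpoint exponent $2/p$. Also, one step of the proof uses compactness. The $\Lambda(p)$ constant and the parameters built into the algorithm depend only on $p$ and $\eps$, but we give no numerical bounds for them.

\subsection{Outline of the construction}

Start with a small group $G$ and a nearly optimal $\Lambda(p)$ set $\Sigma\subseteq G$, found by exhaustive search. The product $\Sigma^t\subseteq G^t$ has the right size, but its $\Lambda(p)$ constant is exponential in $t$. We remove this loss by splitting $\Sigma^t$ into a small number of classes.

\begin{definition}[Good colorings]\label{def:good}
Let $G$ be a finite abelian group, identified with its dual, and let $\Sigma\subseteq G$. A coloring of $\Sigma^t$ is \emph{$(p,T,\gamma)$-good} if it uses at most $|G|^{\gamma t}$ colors and every color class $S$ satisfies $K_p(S)\le T$.
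\end{definition}

Talagrand's theorem implies that $\Sigma^r$ has a good coloring with $T$ independent of $r$. For constant $r$ we can find one by exhaustive search. To color $\Sigma^t$ for large $t$, we place the $t$ coordinates on the edges of an $r$-regular expander. The color of a word records the color of the $r$ symbols seen at each vertex, together with the syndrome of the word in a linear code of high rate. We prove that this coloring is good, with a constant that does not depend on $t$ or $G$.

This already handles $\F_2^d$. For the integers we read a word as the digits of a number. This preserves the $\Lambda(p)$ constant only when the base is large compared with the number of digits. We therefore reduce the size of the problem twice, from $N$ to $\poly(\log N)$ and then to $\poly(\log\log N)$, before we search exhaustively.

\subsection{Iterated projections and matching marginals}

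The analysis has parallels with two ideas from the generator of Kothari and Meka \cite{KM15} for spherical caps. The first, which we follow loosely, is to pass a linear form through a chain of projections and follow the length of the projected vector. The second is that a truly random step can be replaced by a pseudorandom step that agrees with it only in low-order statistics, provided some additional structure turns this weak agreement into a strong one.

Let $f=\sum_sa_s\chi_s$ have its frequencies in one color class. Averaging $|f|^2$ over the coordinates at a vertex $v$ gives the squared length of a projection of the vector $(a_s\chi_s(x))_s$, namely the one that adds up the entries whose indices agree at $v$. Because the local coloring is good, each such step costs only a constant factor in $L_p$. So it is enough to show that a \emph{bounded} number of steps makes the density $\Phi=|f|^p/\|f\|_p^p$ nearly uniform.

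An entropy argument shows that after boundedly many steps, $\Phi$ nearly factorizes along a truly random pair of vertices $(u,v)$. That is, for translations $h$ and $k$ supported at $u$ and $v$,
\[
\Phi(x)\,\Phi(x+h+k)\approx\Phi(x+h)\,\Phi(x+k).
\]
We then replace the random pair by a pseudorandom one, the two ends of an edge. The expander mixing lemma does not control the joint law of the four values above, but it does control the joint law of certain triples. We show that these marginals force the same identity on edges. The two ends of an edge share a coordinate, so the identity says that $\Phi$ is nearly invariant in that coordinate. The distance of the code then makes $\Phi$ nearly constant.

\subsection{Other related work}

The closest earlier constructions allow a constant that grows like $N^{o(1)}$. One can take numbers whose digits lie in one of Bourgain's sets, as \L aba and Wang \cite{LW18} do for Cantor sets. For special values of $p$, one can take lattice points on a paraboloid and apply the decoupling theorem of Bourgain and Demeter \cite{BD15}. These estimates do not give a bounded constant, which is what the definition of a $\Lambda(p)$ set requires. Guth \cite{Gut25} surveys the computational obstacles to certifying estimates of this kind for random matrices.

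Explicit Euclidean sections have mostly been studied in $\ell_1$. Indyk \cite{Ind07} uses iterated uncertainty principles, Guruswami, Lee and Razborov \cite{GLR10} use expander codes, and Indyk and Szarek \cite{IS10} use tensor powers. Iterated dimension reduction appears before \cite{KM15} in the work of Kane, Meka and Nelson \cite{KMN11}.

Imposing local constraints at the vertices of a graph is due to Tanner \cite{Tan81}. Expanders were used by Alon, Edmonds and Luby \cite{AEL95}, and more recently by Jeronimo, Mittal, Srivastava and Tulsiani \cite{JMST25}, to carry properties of a small optimal code over to long codes. Our entropy argument resembles correlation rounding \cite{RT12}. The inequality behind Lemma~\ref{lem:marginals} is the one applied to commuting moves in the Bochner method of Caputo, Dai Pra and Posta \cite{CDP09}.

\section{Preliminaries}

We use the following notation.
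\begin{enumerate}
\item $e(\theta)=e^{2\pi i\theta}$ and $\Z_P=\Z/P\Z$. Logarithms are natural unless a base is shown.
\item A finite abelian group is identified with its dual, coordinatewise in the case of products. The character indexed by $s$ is $\chi_s$. The constant $K_p(S)$ is defined as in \eqref{eq:lambda}, using the characters $\chi_s$.
\item Expectations and $L_p$ norms on a group refer to the uniform probability measure. A \emph{density} is a function $\Phi\ge0$ with $\E\Phi=1$. We write $x\sim\Phi$ for a sample from it, and $\Ent(\Phi)=\E[\Phi\log\Phi]$.
\end{enumerate}

The elementary facts in this section are proved in Appendix~\ref{app:proofs}.

\begin{fact}\label{fact:basic}
$K_p(S\times S')\le K_p(S)K_p(S')$, and $K_p(G)^2\le|G|^{1-2/p}$ for a finite group $G$. If $S\subseteq G$, then $|S|\le K_p(S)^2|G|^{2/p}$. If $S\subseteq\{0,\dots,N-1\}$, then $|S|\le4K_p(S)^2(4N)^{2/p}$.
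\end{fact}

\subsection{Averaging projections}

For a subgroup $H$ of a finite abelian group $V$, let $\Pi_H\Phi(x)=\E_{h\in H}\Phi(x+h)$. This is the orthogonal projection onto $H$-invariant functions. These projections commute, and $\Pi_H\Pi_{H'}=\Pi_{H+H'}$.

\begin{definition}[Flatness]
Let $b>1$ and $A\ge1$. A function $\Phi\ge0$ is \emph{$(b,A)$-flat along $H$} if the reverse H\"older inequality $(\Pi_H(\Phi^b))^{1/b}\le A\,\Pi_H\Phi$ holds at every point.
\end{definition}

\begin{fact}\label{fact:flat}
Let $\Phi$ be $(b,A)$-flat along $H$, and let $H'$ be any subgroup.
\begin{enumerate}
\item $\Pi_{H'}\Phi$ is $(b,A)$-flat along $H$.
\item If $\Phi$ is also $(b,A')$-flat along $H'$, then it is $(b,AA')$-flat along $H+H'$.
\item If $\Phi$ is a density, then $\E_{x\sim\Phi}\big[(\Phi(x)/\Pi_H\Phi(x))^{b-1}\big]\le A^b$, and
\[
0\le\Ent(\Phi)-\Ent(\Pi_H\Phi)\le\frac{b\log A}{b-1}.
\]
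\end{enumerate}
\end{fact}

\subsection{Expanders and codes}

A regular graph is a \emph{$\lambda$-expander} if all nontrivial eigenvalues of its normalized adjacency matrix lie in $[-\lambda,\lambda]$. We write $\E_{u,v}$ for the average over independent uniform vertices, and $\E_{u\sim v}$ for the average over directed edges.

\begin{fact}[Alon \cite{Alo21}]\label{fact:alon}
For every fixed $r\ge3$ and all sufficiently large even $m$, an $r$-regular $(3/\sqrt r)$-expander on $m$ vertices can be constructed deterministically in time $\poly(m)$.
\end{fact}

\begin{fact}[Expander mixing]\label{fact:mixing}
Suppose that to each vertex $u$ of a $\lambda$-expander we attach complex functions $F_u,F'_u$ of $L_2$ norm at most $1$ on a common probability space. Then
\[
\big|\E_{u\sim v}\E[F_uF'_v]-\E_{u,v}\E[F_uF'_v]\big|\le\lambda.
\]
\end{fact}

\begin{fact}[Varshamov's code]\label{fact:code}
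For every $\gamma\in(0,1)$ there is $\delta>0$ with the following property. For all sufficiently large $t$, one can find in time $2^{O(t)}$ a matrix $B\in\{0,1\}^{\lfloor\gamma t\rfloor\times t}$ such that, for every finite abelian $2$-group $G$, every nonzero $d\in G^t$ with $Bd=0$ has at least $\delta t$ nonzero coordinates.
\end{fact}

\section{$\Lambda(p)$ sets from good colorings}

In this section we derive Theorem~\ref{thm:main} from the following two results, which are proved in later sections. The first lifts a coloring of short words to a coloring of long words.

\begin{theorem}[Lifting; see Section~\ref{sec:lift}]\label{thm:lift}
For all $p'>p>2$, $T\ge1$ and $\gamma\in(0,1)$, there are constants $r,t_0,T'$ with the following property. Let $G$ be a nontrivial finite abelian $2$-group, let $\Sigma\subseteq G$, and let $t\ge t_0$ be a multiple of $r$. Given a $(p',T,\gamma)$-good coloring of $\Sigma^r$, one can compute a $(p,T',3\gamma)$-good coloring of $\Sigma^t$ in time $\poly(|G|^t)$.
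\end{theorem}

The second supplies the colorings of short words. It is essential that its constant $T$ does not depend on $r$, since Theorem~\ref{thm:lift} chooses $r$ after $T$.

\begin{lemma}[Base colorings; see Section~\ref{sec:base}]\label{lem:base}
For all rational $p>2$ and $\gamma\in(0,1)$, there are constants $T,P_0$ with the following property. For every finite abelian group $G$ with $|G|\ge P_0$ and every $r\ge1$, one can find in time $\exp(|G|^{O(r)})$ a set $\Sigma\subseteq G$ of size at least $|G|^{2/p-\gamma}$ and a $(p,T,\gamma)$-good coloring of $\Sigma^r$.
\end{lemma}

We also need to pass from words to numbers.

\begin{lemma}[Digit expansions]\label{lem:digits}
Let $P,M$ be powers of two with $M\ge16\ell rP$. For $s\in\Z_P^\ell=\{0,\dots,P-1\}^\ell$, let $\rho(s)=\sum_{j=0}^{\ell-1}s_jM^j$. Apply $\rho$ to each of the $r$ blocks of $\Z_P^{\ell r}$. Then every $S\subseteq\Z_P^{\ell r}$ satisfies $K_p(\rho(S))\le2K_p(S)$, whether $\rho(S)$ is viewed in $(\Z_{M^\ell})^r$ or in $\Z^r$.
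\end{lemma}

\begin{proof}
Let $f(\theta)=\sum_{s\in S}a_se(\ip{\rho(s)}{\theta})$. Here $\theta$ ranges over the group $\Theta=(M^{-\ell}\Z/\Z)^r$ in the first case and $\Theta=(\R/\Z)^r$ in the second. For a block $x\in\Z_P^\ell$, put $y(x)=\sum_jx_j/(PM^j)$. Applied blockwise, $y$ takes values in $\Theta$. Since $P$ divides $M$, in each block we have
\[
\rho(s)\,y(x)\equiv\frac{\ip{s}{x}}{P}+\sum_j\frac{s_j}{P}\,\xi_j(x)\pmod1,
\qquad\text{where}\quad\xi_j(x)=\sum_{j'>j}x_{j'}M^{j-j'}\in[0,P/M].
\]
Let $j$ now run over all $\ell r$ coordinates, and expand each factor $e(s_j\xi_j(x)/P)$ in a power series:
\[
f(\theta+y(x))=\sum_{k\in\Z_{\ge0}^{\ell r}}\ \prod_j\frac{(2\pi i\,\xi_j(x))^{k_j}}{k_j!}\ \sum_{s\in S}\Big(a_s\,e(\ip{\rho(s)}{\theta})\prod_j(s_j/P)^{k_j}\Big)\chi_s(x).
\]
For fixed $\theta$, each inner sum has $L_p$ norm in $x$ at most $K_p(S)\|a\|_2$. The whole expression therefore has $L_p$ norm at most $\exp(2\pi\ell rP/M)K_p(S)\|a\|_2\le2K_p(S)\|a\|_2$. Raise this to the power $p$ and average over $\theta\in\Theta$.
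\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eps<2/p$ and that $N$ is large. Fix a positive rational $\gamma\le\eps/14$ and rationals $p_2>p_1>p$ with $2/p_2\ge2/p-\gamma$. Choose constants in the following order.
\begin{itemize}
\item Let $T_0$ be given by Lemma~\ref{lem:base} for $p_2$ and $\gamma$.
\item Let $r_1,T_1$ be given by Theorem~\ref{thm:lift} for the exponents $p_2>p_1$, the constant $T_0$, and $\gamma$.
\item Let $r_2,T_2$ be given by Theorem~\ref{thm:lift} for the exponents $p_1>p$, the constant $2T_1$, and $3\gamma$.
\end{itemize}

Next we choose the sizes. Put $L=\log_2N$. Let $P$ be the least power of two with $P^\gamma\ge(\log L)^2$, and let $\ell$ be the least multiple of $r_1$ with $P^{\gamma\ell}\ge32L$. Then $\ell\to\infty$ and $\ell=O(\log L)$. Hence the least power of two $M_1\ge16\ell r_2P$ satisfies $M_1\le P^{1+\gamma}$. Put $Q=M_1^\ell$, so that
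\[
P^\ell\le Q\le P^{(1+\gamma)\ell},\qquad Q^\gamma\ge32L,\qquad Q=L^{O(1)}.
\]
Let $t$ be the largest multiple of $r_2$ with $Q^{(1+\gamma)t}\le N$. Then $t\to\infty$, $t\le L$ and $Q^{(1+\gamma)t}=N^{1-o(1)}$. The least power of two $M_2\ge16tQ$ satisfies $M_2\le Q^{1+\gamma}$.

The construction has five steps.
\begin{enumerate}
\item Use Lemma~\ref{lem:base} to find $\Sigma\subseteq\Z_P$ with $|\Sigma|\ge P^{2/p-2\gamma}$ and a $(p_2,T_0,\gamma)$-good coloring of $\Sigma^{r_1}$.
\item Lift it to a $(p_1,T_1,3\gamma)$-good coloring of $\Sigma^{\ell r_2}$.
\item Read blocks of $\ell$ symbols in base $M_1$. This maps $\Sigma^\ell$ injectively onto a set $\Sigma'\subseteq\Z_Q$. By Lemma~\ref{lem:digits}, the induced coloring of $(\Sigma')^{r_2}$ is $(p_1,2T_1,3\gamma)$-good.
\item Lift it to a $(p,T_2,9\gamma)$-good coloring of $(\Sigma')^t$.
\item Take a largest color class, read its words in base $M_2$, and output the resulting set $S_N$.
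\end{enumerate}

The elements of $S_N$ are smaller than $M_2^t\le N$, and $K_p(S_N)\le2T_2$ by Lemma~\ref{lem:digits}. For the size, note that $|\Sigma'|\ge Q^{(2/p-2\gamma)/(1+\gamma)}\ge Q^{2/p-3\gamma}$. Therefore
\[
|S_N|\ge|\Sigma'|^tQ^{-9\gamma t}\ge Q^{(2/p-12\gamma)t}\ge N^{2/p-14\gamma}\ge N^{2/p-\eps}.
\]
The first step takes time $\exp((\log\log N)^{O(1)})$, and the others take time $\poly(N)$.
\end{proof}

\subsection{Infinite sets, Walsh functions and Euclidean sections}

\begin{corollary}
For all $2<p<q$, there is a set $S$ of positive integers that is $\Lambda(p)$ but not $\Lambda(q)$, such that $S\cap[1,N]$ can be listed in time $\poly(N)$. For any prescribed $\eps>0$, it can be chosen with $|S\cap[1,N]|=\Omega(N^{2/p-\eps})$.
\end{corollary}

\begin{proof}
Decrease $\eps$ so that $2/p-\eps>2/q$, and let $S=\bigcup_{k\ge0}(2^k+S_{2^k})$. Suppose $f$ has frequencies in $S$, and let $f_k$ be its part with frequencies in $[2^k,2^{k+1})$. The Littlewood--Paley inequality and the triangle inequality in $L_{p/2}$ give
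\[
\|f\|_p^2\le C_p\Big\|\sum_k|f_k|^2\Big\|_{p/2}\le C_p\sum_k\|f_k\|_p^2=O(\|f\|_2^2).
\]
So $S$ is $\Lambda(p)$. By Fact~\ref{fact:basic}, it is too dense to be $\Lambda(q)$.
\end{proof}

\begin{theorem}[Walsh functions]\label{thm:walsh}
For all $p>2$ and $\eps>0$, there is a deterministic algorithm that, given $d$, lists in time $2^{O(d)}$ a set $S\subseteq\F_2^d$ with $|S|\ge2^{(2/p-\eps)d}$ and $K_p(S)=O(1)$.
\end{theorem}

\begin{proof}
We may assume that $d$ is large. Take a small rational $\gamma\le\eps/6$ and a rational $p'>p$ with $2/p'\ge2/p-\gamma$. Apply Lemma~\ref{lem:base} with exponent $p'$ to $G=\F_2^c$, where $c$ is a large constant. Then apply Theorem~\ref{thm:lift}, with $t$ the largest multiple of $r$ for which $ct\le d$. A largest color class has at least $|G|^{(2/p-5\gamma)t}\ge2^{(2/p-\eps)d}$ elements. Pad its words with zeros.
\end{proof}

\begin{corollary}
For all $p>2$ and $\eps>0$, one can construct in time $\poly(n)$ a matrix $A\in\{-1,1\}^{m\times n}$ with $m=O(n^{p/2+\eps})$ such that
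\[
\|w\|_2\le m^{-1/p}\|Aw\|_p\le O(1)\cdot\|w\|_2\qquad\text{for all }w\in\R^n.
\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:walsh} with a sufficiently small error in the exponent, and with the least $d$ for which it guarantees $n$ characters. Use $n$ of them as the columns of $A$. The lower bound holds because the characters are orthonormal and $p\ge2$.
\end{proof}

Every embedding of $\ell_2^n$ into $\ell_p^m$ with constant distortion needs $m=\Omega(n^{p/2})$ \cite{FLM77}. The next two sections prove Theorem~\ref{thm:lift}.

\section{From matching marginals to invariance}\label{sec:key}

In this section, $V$ is a finite abelian group, and each vertex $u$ of a regular graph is assigned a subgroup $H_u\subseteq V$. Write $\Pi_u=\Pi_{H_u}$. For a density $\Phi$ and vertices $u,v$, define
\[
\Phi^{uv}=\frac{\Pi_u\Phi\cdot\Pi_v\Phi}{\Pi_u\Pi_v\Phi},
\]
with the value $0$ where the denominator vanishes. Since $\Pi_u\Phi^{uv}=\Pi_u\Phi$, this is again a density. It is invariant under $H_u\cap H_v$. For $h\in H_u$ and $k\in H_v$, it satisfies
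\begin{equation}\label{eq:rectangle}
\Phi^{uv}(x)\,\Phi^{uv}(x+h+k)=\Phi^{uv}(x+h)\,\Phi^{uv}(x+k).
\end{equation}
We think of $\Phi$ as factorizing along $(u,v)$ when $\Phi$ is close to $\Phi^{uv}$. The main result of this section is that factorization passes from random pairs to edges.

\begin{lemma}\label{lem:key}
For all $b>1$, $A\ge1$ and $\zeta>0$, there is $\eta>0$ with the following property. Suppose that the graph is an $\eta$-expander and that $\Phi$ is a density which is $(b,A)$-flat along every $H_u$. Then
\[
\E_{u,v}\|\Phi-\Phi^{uv}\|_1\le\eta\qquad\Longrightarrow\qquad\E_{u\sim v}\|\Phi-\Phi^{uv}\|_1\le\zeta.
\]
The number $\eta$ does not depend on the group, the subgroups or the graph.
\end{lemma}

The distance $\|\Phi-\Phi^{uv}\|_1$ is not given to us as an inner product of a function of $u$ with a function of $v$, so Fact~\ref{fact:mixing} does not apply directly. We apply it to two-dimensional marginals instead and then use the following uniqueness statement.

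\begin{lemma}\label{lem:marginals}
Let $\mu,\mu'$ be two laws of a triple $(X,Y,Z)\in[0,\infty)^3$. Suppose that $Z=XY$ almost surely under $\mu$ and that $\E_\mu Z<\infty$. Suppose also that
\begin{enumerate}
\item the laws of $(X,Y)$ under $\mu$ and $\mu'$ agree;
\item on $\{Z>0\}$, the laws of $(X,Z)$ agree, and so do the laws of $(Y,Z)$.
\end{enumerate}
Then $Z=XY$ almost surely under $\mu'$.
\end{lemma}

\begin{proof}
Put $m=\E_\mu Z=\E_\mu[XY]$. The hypotheses give $\E_{\mu'}Z=\E_{\mu'}[XY]=m$. If $m=0$ we are done. Otherwise, let $\nu$ be the probability measure with density $Z/m$ with respect to $\mu'$.

By the second hypothesis, $X,Y,Z$ are positive $\nu$-almost surely. Moreover, $\log Y$ and $\log(Z/X)$ have the same law under $\nu$. Indeed, each is a function of one of the matched pairs, and the two are equal on $\{Z>0\}$ under $\mu$. Let $W=\log Y-\log(Z/X)$. Then
\begin{equation}\label{eq:expW}
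\E_\nu e^W=\frac1m\E_{\mu'}[XY;\,Z>0]\le1,
\end{equation}
so the positive part of $W$ is integrable.

We claim that $\E_\nu W=0$. Truncate both $\log Y$ and $\log(Z/X)$ to $[-R,R]$, and let $W_R$ be the difference of the truncations. It has mean zero, and its positive and negative parts increase to those of $W$ as $R\to\infty$. The claim follows by monotone convergence.

Now \eqref{eq:expW} gives $\E_\nu[e^W-1-W]\le0$. The integrand is positive unless $W=0$, so $Z=XY$ almost surely on $\{Z>0\}$. Equality then holds in \eqref{eq:expW}, which shows that $XY=0$ almost surely on $\{Z=0\}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Suppose the lemma fails for some $b,A,\zeta$, and take a sequence of counterexamples with $\eta\to0$. All limits below are along this sequence.

Consider two experiments. In the \emph{random experiment}, $u$ and $v$ are independent uniform vertices. In the \emph{edge experiment}, $(u,v)$ is a uniform directed edge. In both, we then draw $x\sim\Phi$, $h\in H_u$ and $k\in H_v$ independently, with $h,k$ uniform, and set
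\[
X=\frac{\Phi(x+h)}{\Phi(x)},\qquad Y=\frac{\Phi(x+k)}{\Phi(x)},\qquad Z=\frac{\Phi(x+h+k)}{\Phi(x)}.
\]
Each of these has expectation at most $1$, so the laws of $(X,Y,Z)$ are tight. After passing to a subsequence, they converge weakly to a law $\mu$ in the random experiment and to a law $\mu'$ in the edge experiment. By Fatou's lemma, $\E_\mu Z\le1$.

\begin{claim}\label{cl:one}
$Z=XY$ almost surely under $\mu$.
\end{claim}

\begin{proof}
For each $w\in\{0,h,k,h+k\}$, the random experiment satisfies
\[
\E\,\frac{|\Phi(x+w)-\Phi^{uv}(x+w)|}{\Phi(x)}\le\E_{u,v}\|\Phi-\Phi^{uv}\|_1\to0.
\]
Divide \eqref{eq:rectangle} by $\Phi(x)^2$. Its four factors then differ from $1,Z,X,Y$ by quantities that tend to zero in probability. By tightness, $Z-XY\to0$ in probability.
\end{proof}

\begin{claim}\label{cl:two}
The laws $\mu$ and $\mu'$ satisfy conditions 1 and 2 of Lemma~\ref{lem:marginals}.
\end{claim}

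\begin{proof}
Let $\alpha,\beta:[0,\infty)\to[-1,1]$ be continuous. Given $u$ and $v$, the expectation of $\alpha(X)\beta(Y)$ equals $\E_{x\sim\Phi}[F_u(x)F'_v(x)]$, where
\[
F_u(x)=\E_{h\in H_u}\,\alpha\Big(\frac{\Phi(x+h)}{\Phi(x)}\Big),\qquad
F'_v(x)=\E_{k\in H_v}\,\beta\Big(\frac{\Phi(x+k)}{\Phi(x)}\Big).
\]
By Fact~\ref{fact:mixing}, the two experiments give expectations within $\eta$ of each other. This proves condition 1.

For condition 2, fix $\xi\in\R$ and use the test function $\alpha(X)Z^{1/2+i\xi}$, taken to be $0$ when $Z=0$. Change variables to $y=x+h$. Given $u$ and $v$, the expectation of the test function equals $\E_y[F_u(y)F'_v(y)]$, where $y$ is now uniform in $V$ and
\[
F_u(y)=\E_{h\in H_u}\Big[\alpha\Big(\frac{\Phi(y)}{\Phi(y-h)}\Big)\Phi(y-h)^{1/2-i\xi}\Big],\qquad
F'_v(y)=\E_{k\in H_v}\big[\Phi(y+k)^{1/2+i\xi}\big].
\]
Terms with $\Phi(y-h)=0$ count as zero. By the Cauchy--Schwarz inequality, $|F_u|^2\le\Pi_u\Phi$ and $|F'_v|^2\le\Pi_v\Phi$. Both functions therefore have $L_2$ norm at most $1$, and Fact~\ref{fact:mixing} applies again.

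The test function is continuous and has second moment at most $1$, so we may pass to the limit:
\[
\E_\mu\big[\alpha(X)\sqrt Z\,e^{i\xi\log Z}\big]=\E_{\mu'}\big[\alpha(X)\sqrt Z\,e^{i\xi\log Z}\big].
\]
This holds for all $\alpha$ and $\xi$. By uniqueness of Fourier transforms of finite measures, the laws of $(X,Z)$ agree on $\{Z>0\}$. The statement for $(Y,Z)$ follows by exchanging $(u,h)$ and $(v,k)$.
\end{proof}

By Claims~\ref{cl:one} and~\ref{cl:two} and Lemma~\ref{lem:marginals}, $Z-XY\to0$ in probability in the edge experiment. We work in that experiment for the rest of the proof. Condition on $(u,v,x)$. Then $X$ and $Y$ are independent, and the conditional means of $X,Y,Z$ are
\[
\bar X=\frac{\Pi_u\Phi(x)}{\Phi(x)},\qquad\bar Y=\frac{\Pi_v\Phi(x)}{\Phi(x)},\qquad\bar Z=\frac{\Pi_u\Pi_v\Phi(x)}{\Phi(x)}.
\]
By flatness and Fact~\ref{fact:flat}(2), the conditional $L_b$ norms of $XY$ and $Z$ are at most $A^2\bar X\bar Y$ and $A^2\bar Z$.

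For fixed $R$, the event $\{\bar X,\bar Y,\bar Z\le R\}$ has probability at least $1-3/R$. On this event, $Z-XY$ is bounded in $L_b$ and tends to zero in probability, so it tends to zero in $L_1$. Taking conditional expectations and then letting $R$ grow, we get $\bar Z-\bar X\bar Y\to0$ in probability.

By Fact~\ref{fact:flat}(2) and (3), $\E[\bar Z^{-(b-1)}]\le A^{2b}$, so $1/\bar Z$ is tight. Hence
\[
\frac{\Phi^{uv}(x)}{\Phi(x)}=\frac{\bar X\bar Y}{\bar Z}\to1\qquad\text{in probability.}
\]
Finally, $\Phi$ and $\Phi^{uv}$ are both densities, so
\[
\E_{u\sim v}\|\Phi-\Phi^{uv}\|_1=2\,\E\Big[\Big(1-\frac{\Phi^{uv}(x)}{\Phi(x)}\Big)_+\Big]\to0.
\]
This contradicts the choice of the counterexamples.
\end{proof}

\section{Lifting colorings along expanders}\label{sec:lift}

We now prove Theorem~\ref{thm:lift}. We are given $p'>p>2$, $T$ and $\gamma$. Let $\delta$ be as in Fact~\ref{fact:code}, and set
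\[
b=p'/p,\qquad A=T^p,\qquad\zeta=\delta/32.
\]
Let $\eta$ be given by Lemma~\ref{lem:key} for these values, and choose $r\ge3$ with $3/\sqrt r\le\eta$. Take $t_0$ large enough for Facts~\ref{fact:alon} and~\ref{fact:code}.

Build an $r$-regular $\eta$-expander on $2t/r$ vertices. Identify its $t$ edges with the coordinates of $V=G^t$, and fix an order on the edges at each vertex. For $s\in\Sigma^t$, let $s|_u\in\Sigma^r$ be the restriction of $s$ to the edges at $u$. With $B$ the matrix of Fact~\ref{fact:code}, define
\begin{equation}\label{eq:color}
\mathsf{color}(s)=\Big(\big(\text{the given color of }s|_u\big)_u,\ Bs\Big).
\end{equation}
This uses at most $(|G|^{\gamma r})^{2t/r}|G|^{\gamma t}=|G|^{3\gamma t}$ colors, and it can be tabulated in time $\poly(|G|^t)$. It remains to bound the $\Lambda(p)$ constant of each class.

Fix a class $S$ and a nonzero $f=\sum_{s\in S}a_s\chi_s$. For an edge $e$, let $H_e\subseteq V$ be the copy of $G$ in coordinate $e$, and write $\Pi_e=\Pi_{H_e}$. For a vertex $u$, let $H_u$ be the sum of the $H_e$ over the edges at $u$. Let
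\[
\mathcal C=\{d\in G^t:Bd=0\},
\]
and call a function on $V$ \emph{periodic} if its Fourier transform is supported on $\mathcal C$. Since $\mathcal C$ is a subgroup, this means that the function is invariant under the annihilator of $\mathcal C$. Periodicity is therefore preserved by pointwise operations and by every $\Pi_H$.

The first lemma records what the two parts of \eqref{eq:color} provide.

\begin{lemma}\label{lem:local}
The function $|f|^2$ is $(p/2,T^2)$-flat along every $H_u$. The density $\Phi=|f|^p/\|f\|_p^p$ is periodic and $(b,A)$-flat along every $H_u$.
\end{lemma}

\begin{proof}
For fixed $x$, the function $h\mapsto f(x+h)$ on $H_u\cong G^r$ has all its frequencies in one class of the given coloring. Thus, pointwise,
\[
(\Pi_u|f|^p)^{1/p}\le(\Pi_u|f|^{p'})^{1/p'}\le T(\Pi_u|f|^2)^{1/2}\le T(\Pi_u|f|^p)^{1/p}.
\]
This gives both flatness statements. All elements of $S$ have the same syndrome, so $|f|^2$ is periodic, and hence so is $\Phi$.
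\end{proof}

Next, boundedly many projections make $\Phi$ factorize along random pairs.

\begin{lemma}\label{lem:chain}
There are vertices $v_1,\dots,v_J$, where
\[
J\le J_0:=\frac{2b\log A}{(b-1)\eta^2},
\]
such that $\Psi=\Pi_{v_J}\cdots\Pi_{v_1}\Phi$ satisfies $\E_{u,v}\|\Psi-\Psi^{uv}\|_1\le\eta$.
\end{lemma}

\begin{proof}
For a density $\Psi$, define the potential
\[
\Delta(\Psi)=\E_u\big[\Ent(\Psi)-\Ent(\Pi_u\Psi)\big]\ge0.
\]
By Lemma~\ref{lem:local} and Fact~\ref{fact:flat}(3), $\Delta(\Phi)\le b\log A/(b-1)$. Since $\E[\Psi\log\Pi_H\Psi]=\Ent(\Pi_H\Psi)$ for every subgroup $H$, we have
\[
\Ent(\Psi)-\Ent(\Pi_u\Psi)-\Ent(\Pi_v\Psi)+\Ent(\Pi_u\Pi_v\Psi)
=\E\Big[\Psi\log\frac{\Psi}{\Psi^{uv}}\Big]\ge\frac12\|\Psi-\Psi^{uv}\|_1^2.
\]
The last step is Pinsker's inequality. Averaging over $u$ and $v$ gives
\[
\Delta(\Psi)-\E_v\Delta(\Pi_v\Psi)\ge\tfrac12\big(\E_{u,v}\|\Psi-\Psi^{uv}\|_1\big)^2.
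\]
Start with $\Psi=\Phi$. As long as the conclusion fails, replacing $\Psi$ by a suitable $\Pi_v\Psi$ lowers the potential by more than $\eta^2/2$. This can happen at most $J_0$ times.
\end{proof}

The last lemma converts invariance in a typical coordinate into uniformity.

\begin{lemma}\label{lem:poincare}
Every periodic density $\Psi$ satisfies $\|\Psi-1\|_1^2\le(4/\delta)\,\E_e\|\Psi-\Pi_e\Psi\|_1$, where $e$ is a uniform edge.
\end{lemma}

\begin{proof}
Let $\psi=\sqrt\Psi$ and $m=\E\psi$. The function $\psi$ is periodic, and $\Pi_e$ annihilates $\chi_d$ exactly when $d_e\ne0$. By Parseval's identity and Fact~\ref{fact:code},
\[
\delta(1-m^2)\le\E_e\|\psi-\Pi_e\psi\|_2^2\le\E_e\big\|\sqrt\Psi-\sqrt{\Pi_e\Psi}\big\|_2^2\le\E_e\|\Psi-\Pi_e\Psi\|_1.
\]
The middle step holds because $\Pi_e\psi$ is the closest $H_e$-invariant function to $\psi$. Finally,
\[
\|\Psi-1\|_1^2\le\|\psi-1\|_2^2\,\|\psi+1\|_2^2=4(1-m^2).\qedhere
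\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Let $\Psi=\Pi_H\Phi$ be as in Lemma~\ref{lem:chain}, where $H=H_{v_1}+\dots+H_{v_J}$. This density is periodic. By Fact~\ref{fact:flat}(1), it is $(b,A)$-flat along every $H_u$. Lemma~\ref{lem:key} therefore gives $\E_{u\sim v}\|\Psi-\Psi^{uv}\|_1\le\zeta$.

If $e$ joins $u$ and $v$, then $H_e\subseteq H_u\cap H_v$, so $\Pi_e\Psi^{uv}=\Psi^{uv}$. It follows that $\|\Psi-\Pi_e\Psi\|_1\le2\|\Psi-\Psi^{uv}\|_1$. By Lemma~\ref{lem:poincare}, $\|\Psi-1\|_1^2\le8\zeta/\delta=1/4$. Hence
\[
\E\big[\Psi^{2/p}\big]\ge\E[\min(\Psi,1)]=1-\tfrac12\|\Psi-1\|_1\ge\tfrac34.
\]

On the other hand, $|f|^2$ is $(p/2,T^{2J})$-flat along $H$, by Lemma~\ref{lem:local} and Fact~\ref{fact:flat}(2). So, pointwise,
\[
\Psi^{2/p}=\frac{(\Pi_H|f|^p)^{2/p}}{\|f\|_p^2}\le T^{2J}\,\frac{\Pi_H|f|^2}{\|f\|_p^2}.
\]
Taking expectations gives $\|f\|_p^2\le\frac43T^{2J}\|f\|_2^2$. Thus $K_p(S)\le T':=2T^{J_0}$, which depends only on $p,p',T$ and $\gamma$.
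\end{proof}

\section{Constructing base colorings}\label{sec:base}

It remains to prove Lemma~\ref{lem:base}. We use Talagrand's extension of Bourgain's theorem. It is proved for all $2$-smooth Banach spaces, and we need only the following consequence for $L_p$.

\begin{fact}[Talagrand {\cite[Theorem 1.2]{Tal95}}; see also {\cite[Section 19.3]{Tal21}}]\label{fact:talagrand}
For all $p\ge2$ and $\eps\in(0,1)$, there is $C\ge1$ with the following property. Let $\varphi_1,\dots,\varphi_m$ lie in the unit ball of an $L_p$ space, and let $\tau\ge1$ satisfy $\|\sum_ja_j\varphi_j\|_p^2\le\tau\sum_j|a_j|^2$ for all coefficients $a$. Then there is a set $I\subseteq\{1,\dots,m\}$ with $|I|\ge m^{1-\eps}/(C\tau)$ such that
\[
\Big\|\sum_{j\in I}a_j\varphi_j\Big\|_p\le C\Big(\sum_{j\in I}|a_j|^2\Big)^{1/2}\qquad\text{for all }a.
\]
\end{fact}

The complex case follows from the real case by viewing complex $L_p$ as a real space and splitting the coefficients into real and imaginary parts.

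\begin{proof}[Proof of Lemma~\ref{lem:base}]
Let $\eps=\gamma/4$, and let $C$ be given by Fact~\ref{fact:talagrand}. Take $P_0$ so large that every $n\ge P_0$ satisfies $n^\eps\ge C^3$ and $n^{2\eps}\ge1+\log n$.

First apply Fact~\ref{fact:talagrand} to all the characters of $G$, with $\tau=|G|^{1-2/p}$. This gives $\Sigma\subseteq G$ with $K_p(\Sigma)\le C$ and $|\Sigma|\ge|G|^{2/p-\eps}/C\ge|G|^{2/p-\gamma}$.

By Fact~\ref{fact:basic}, every $R\subseteq\Sigma^r$ has $K_p(R)\le C^r$. So by Fact~\ref{fact:talagrand}, every nonempty such $R$ contains a subset with $\Lambda(p)$ constant at most $C$ and size at least
\[
\frac{|R|^{1-\eps}}{C^{2r+1}}\ge|R|\cdot|G|^{-2\eps r}.
\]
Start with $R=\Sigma^r$, and repeatedly remove such a subset and give it a new color. Each step removes at least a $|G|^{-2\eps r}$ fraction of what remains. The number of colors is therefore at most
\[
1+|G|^{2\eps r}\log(|G|^r)\le|G|^{2\eps r}(1+\log|G|)^r\le|G|^{4\eps r}=|G|^{\gamma r}.
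\]
So a $(p,C,\gamma)$-good coloring exists.

To find a good coloring, note that $K_p(R)$ can be estimated within a factor of $2$ by evaluating the $L_p$ norm on a $\frac14$-net of the unit sphere of coefficients. This takes time $\exp(|G|^{O(r)})$. Try all sets $\Sigma$ of the required size and all colorings of $\Sigma^r$ with at most $|G|^{\gamma r}$ colors. Accept the first one for which every class has estimate at most $2C$. The search succeeds within the stated time, and the result is $(p,4C,\gamma)$-good.
\end{proof}

\begin{thebibliography}{JMST25}\small

\bibitem[AEL95]{AEL95} N.~Alon, J.~Edmonds and M.~Luby. Linear time erasure codes with nearly optimal recovery. In \emph{FOCS}, 1995.

\bibitem[Alo21]{Alo21} N.~Alon. Explicit expanders of every degree and size. \emph{Combinatorica}, 41:447--463, 2021.

\bibitem[BC62]{BC62} R.~C. Bose and S.~Chowla. Theorems in the additive theory of numbers. \emph{Comment. Math. Helv.}, 37:141--147, 1962.

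\bibitem[BD15]{BD15} J.~Bourgain and C.~Demeter. The proof of the $l^2$ decoupling conjecture. \emph{Ann. of Math.}, 182:351--389, 2015.

\bibitem[Bou89]{Bou89} J.~Bourgain. Bounded orthogonal systems and the $\Lambda(p)$-set problem. \emph{Acta Math.}, 162:227--245, 1989.

\bibitem[CDP09]{CDP09} P.~Caputo, P.~Dai Pra and G.~Posta. Convex entropy decay via the Bochner--Bakry--Emery approach. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 45:734--753, 2009.

\bibitem[FLM77]{FLM77} T.~Figiel, J.~Lindenstrauss and V.~Milman. The dimension of almost spherical sections of convex bodies. \emph{Acta Math.}, 139:53--94, 1977.

\bibitem[GLR10]{GLR10} V.~Guruswami, J.~R. Lee and A.~Razborov. Almost Euclidean subspaces of $\ell_1^N$ via expander codes. \emph{Combinatorica}, 30:47--68, 2010.

\bibitem[Gut25]{Gut25} L.~Guth. Large value estimates in number theory, harmonic analysis, and computational complexity. arXiv preprint, 2025.

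\bibitem[Ind07]{Ind07} P.~Indyk. Uncertainty principles, extractors, and explicit embeddings of $\ell_2$ into $\ell_1$. In \emph{STOC}, 2007.

\bibitem[IS10]{IS10} P.~Indyk and S.~Szarek. Almost-Euclidean subspaces of $\ell_1^N$ via tensor products: a simple approach to randomness reduction. In \emph{RANDOM}, 2010.

\bibitem[JMST25]{JMST25} F.~G. Jeronimo, T.~Mittal, S.~Srivastava and M.~Tulsiani. Explicit codes approaching generalized Singleton bounds. In \emph{STOC}, 2025.

\bibitem[KM15]{KM15} P.~Kothari and R.~Meka. Almost optimal pseudorandom generators for spherical caps. In \emph{STOC}, 2015.

\bibitem[KMN11]{KMN11} D.~Kane, R.~Meka and J.~Nelson. Almost optimal explicit Johnson--Lindenstrauss families. In \emph{RANDOM}, 2011.

\bibitem[LW18]{LW18} I.~\L aba and H.~Wang. Decoupling and near-optimal restriction estimates for Cantor sets. \emph{Int. Math. Res. Not.}, 2018.

\bibitem[RT12]{RT12} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. In \emph{SODA}, 2012.

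\bibitem[Rud60]{Rud60} W.~Rudin. Trigonometric series with gaps. \emph{J. Math. Mech.}, 9:203--227, 1960.

\bibitem[Tal95]{Tal95} M.~Talagrand. Sections of smooth convex bodies via majorizing measures. \emph{Acta Math.}, 175:273--300, 1995.

\bibitem[Tal21]{Tal21} M.~Talagrand. \emph{Upper and Lower Bounds for Stochastic Processes}. Second edition, Springer, 2021.

\bibitem[Tan81]{Tan81} R.~M. Tanner. A recursive approach to low complexity codes. \emph{IEEE Trans. Inform. Theory}, 27:533--547, 1981.

\end{thebibliography}

\appendix
\section{Deferred proofs}\label{app:proofs}

\begin{proof}[Proof of Fact~\ref{fact:basic}]
For the product bound, write $f(x,y)=\sum_{s\in S}\chi_s(x)f_s(y)$. Integrate in $x$, and then use the triangle inequality in $L_{p/2}$:
\[
\|f\|_p^2\le K_p(S)^2\Big\|\sum_s|f_s|^2\Big\|_{p/2}\le K_p(S)^2\sum_s\|f_s\|_p^2\le K_p(S)^2K_p(S')^2\|f\|_2^2.
\]
The bound on $K_p(G)$ follows from $\|f\|_p^p\le\|f\|_\infty^{p-2}\|f\|_2^2$ and $\|f\|_\infty^2\le|G|\,\|f\|_2^2$.

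For the size bounds, take all coefficients equal to $1$. In a finite group, the sum equals $|S|$ at the origin. On the circle, it has modulus at least $|S|/2$ whenever $|\theta|\le1/(8N)$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:flat}]
By Minkowski's inequality,
\[
\big(\Pi_H((\Pi_{H'}\Phi)^b)\big)^{1/b}\le\Pi_{H'}\big((\Pi_H(\Phi^b))^{1/b}\big)\le A\,\Pi_H\Pi_{H'}\Phi.
\]
This is (1). By (1) with the subgroups exchanged, $\Pi_H\Phi$ is $(b,A')$-flat along $H'$. So
\[
\Pi_{H'}\Pi_H(\Phi^b)\le A^b\,\Pi_{H'}\big((\Pi_H\Phi)^b\big)\le(AA')^b(\Pi_{H'}\Pi_H\Phi)^b,
\]
which is (2). For (3), the expectation in question equals
\[
\E\big[\Pi_H(\Phi^b)/(\Pi_H\Phi)^{b-1}\big]\le A^b\,\E[\Pi_H\Phi]=A^b.
\]
The entropy difference equals $\E_{x\sim\Phi}\log(\Phi(x)/\Pi_H\Phi(x))$, and both bounds on it follow from Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:mixing}]
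At each point of the probability space, the two averages of $F_uF'_v$ differ by at most $\lambda(\E_u|F_u|^2)^{1/2}(\E_v|F'_v|^2)^{1/2}$. Integrate this bound and apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:code}]
Choose $\delta<1/2$ with binary entropy at most $\gamma/2$. Pick the columns of $B$ in turn, so that no column is a sum modulo $2$ of at most $\delta t$ earlier columns. At most $2^{\gamma t/2}<2^{\lfloor\gamma t\rfloor}$ vectors are excluded at each step, so this is possible. Any set of at most $\delta t$ columns is then linearly independent modulo $2$.

Suppose that $Bd=0$ and that $d\ne0$ has fewer than $\delta t$ nonzero coordinates. Let $d'$ be the restriction of $d$ to its support. The corresponding columns of $B$ contain a square submatrix $B'$ of odd determinant, and $B'd'=0$. Multiplying by the adjugate gives $\det(B')\,d'=0$. Multiplication by an odd integer is injective on a $2$-group, so $d'=0$, a contradiction.
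\end{proof}

\end{document}
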